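\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[text={6in,8.5in},centering]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}[equation]{Theorem}
\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem*{rmk}{Remark}
\newtheorem*{qn}{Question}
\numberwithin{equation}{section}

\DeclareMathOperator{\MC}{MC}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Sign}{sign}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\id}{id}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand*\strong[1]{\textbf{\textit{#1}}}

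\begin{document}
\title{Morse complexity in cubulated hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  We show that Morse complexity is a norm on the rational homology of a
  cubulated hyperbolic group in every even degree.  This applies, for example,
  to closed arithmetic hyperbolic manifolds of simplest type.  The reason is
  that every even cohomology class of such a group is, up to a multiple, the
  Chern signature of a finite-dimensional flat Hermitian bundle.  It follows
  that over these groups all higher signatures of even-dimensional manifolds are
  cut-and-paste invariants and vanish on open books.  These results come from a
  realization theorem: every graded linear map from the reduced homology of such
  a group to that of a connected space is, up to a multiple, a transfer followed
  by a continuous map.
\end{abstract}
\maketitle

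\section{Introduction}

The Morse complexity $\MC(M)$ of a closed smooth manifold is the least number of critical points that a Morse function on $M$ can have.  Gromov \cite[\S8$\frac12$]{Gromov} proposed using it to measure homology classes: for $\alpha\in H_d(X;\QQ)$, put
\[\MC(\alpha)=\inf \frac{\MC(M)}{k},\]
where $M\to X$ runs over closed oriented manifolds representing a positive multiple $k\alpha$.  This is a seminorm.  It resembles the simplicial norm, but is much harder to bound from below, because a single handle can be attached in an arbitrarily complicated way.

Manin, Tshishiku and Weinberger \cite{MTW} showed that $\MC(\alpha)$ is zero when $d$ is odd, and that it depends only on the image of $\alpha$ in the homology of $\pi_1X$.  Following Lusztig \cite{Lusztig} and Gromov, they also showed that it is positive if $X$ is a locally symmetric space of nonzero Euler characteristic and $\alpha$ pairs nontrivially with an invariant form.  For a real hyperbolic manifold, the only class of positive degree covered by this is the fundamental class.  They ask what happens, above degree $2$, to the classes which invariant forms do not detect.  They also recall Gromov's question about negatively curved manifolds which are not locally symmetric.

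In this paper we settle both questions when the fundamental group is \strong{cubulated hyperbolic}, meaning that it is word-hyperbolic and acts properly and cocompactly on a CAT(0) cube complex.

\begin{thmA}\label{intro:norm}
  Let $\Gamma$ be a cubulated hyperbolic group and let $d\ge2$ be even.  Then
  every nonzero class in $H_d(\Gamma;\QQ)$ has positive Morse complexity.
  Moreover, $\MC$ is equivalent to the simplicial norm on $H_d(\Gamma;\QQ)$.
\end{thmA}

Together with the vanishing results of \cite{MTW}, this says exactly which classes have positive Morse complexity in a finite complex with such a fundamental group: those of even degree which survive in $H_*(\Gamma;\QQ)$.  Examples include closed hyperbolic $3$-manifolds and closed arithmetic hyperbolic manifolds of simplest type \cite{BHW,BW}, Gromov--Thurston manifolds \cite{Giralt}, and Charney--Davis hyperbolizations \cite{LR}.  That the simplicial norm is a norm on the homology of a hyperbolic group in degrees $\ge2$ is a theorem of Mineyev \cite{Mineyev}.

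Our lower bounds, like those of \cite{MTW}, come from signatures with local coefficients.  Let $V$ be a finite-dimensional complex representation of $\Gamma$ which preserves a nondegenerate Hermitian form.  The associated flat bundle over $B\Gamma$ splits topologically into a positive and a negative definite subbundle, and its \strong{Chern signature} is
\[\gamma(V)=\ch V^+-\ch V^-\in H^{\ev}(\Gamma;\QQ).\]
In \cite{MTW} the representations are restricted from an ambient Lie group, and so produce only invariant forms.  It turns out that $\Gamma$ has enough other representations to produce everything.

\begin{thmA}\label{intro:flat}
  Let $\Gamma$ be a cubulated hyperbolic group.  Every class in
  $H^{\ev}(\Gamma;\QQ)$ has a positive multiple which is the Chern signature of a
  finite-dimensional Hermitian representation of $\Gamma$.
\end{thmA}

Thus every higher signature of an even-dimensional manifold over $\Gamma$ is a rational multiple of the signature of a form on a finite-dimensional vector space.  It therefore inherits the elementary properties of the ordinary signature:

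\begin{cor}\label{cor:books}
  Let $\Gamma$ be a cubulated hyperbolic group.  All higher signatures of closed
  oriented even-dimensional manifolds over $B\Gamma$ are invariant under cutting
  and pasting.  They all vanish on manifolds which fiber over the circle or have
  an open book decomposition.
\end{cor}

This is false for $\Gamma=\ZZ^2$.  Neumann \cite{Neumann} proved invariance for the higher signatures which come from flat bundles.  For other classes, the results of \cite{LLP,LLK} assume a spectral gap in the middle degree on the hypersurface along which one cuts.

We obtain the representations in Theorem \ref{intro:flat} by mapping finite covers of $B\Gamma$ to products of surfaces.  Nothing about the target is needed to construct these maps.  For a finite covering $p:X'\to X$, write $p^!$ for the transfer on homology.

\begin{thmA}\label{intro:realize}
  Let $\Gamma$ be a cubulated hyperbolic group, $Y$ a connected CW complex, and
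  \[\phi_n:H_n(\Gamma;\QQ)\to H_n(Y;\QQ),\qquad n\ge1,\]
  any linear maps.  Then there are a finite covering $p:X'\to B\Gamma$, not
  necessarily connected, a map $f:X'\to Y$, and an integer $k>0$ such that
  $f_*p^!=k\phi_n$ for all $n\ge1$.
\end{thmA}

The closest earlier results concern fundamental classes.  Gaifullin \cite{Gaifullin} showed that certain manifolds built from right-angled reflection groups have finite covers mapping with nonzero degree to any given manifold of the same dimension.  Sun \cite{Sun} proved this for all closed hyperbolic $3$-manifolds, by building a quasiconvex immersed complex, embedding it in a finite cover, and extending a map from it to the whole cover.  Our proof ends in the same way.

The difficulty lies in the intermediate degrees.  The degree of a map can be read off near the preimage of a point.  By contrast, a class of intermediate degree in a hyperbolic manifold lifts to a boundary in the universal cover, so no construction of this local kind detects it.  Our main tool is Proposition \ref{prop:sparse}, which gives a map from a finite cover of $B\Gamma$ back to $B\Gamma$ that sends large balls into single cubes and yet loses no rational homology.  Stable homotopy theory realizes the $\phi_n$ by an immersed complex in place of a covering.  Pulling back along our map makes this complex quasiconvex, much as in strict hyperbolization \cite{CD}, and the theorems of Agol and Haglund--Wise then embed it in a finite cover.

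We do not know whether Theorem \ref{intro:norm} holds for all hyperbolic groups, so Gromov's question remains open for negatively curved manifolds which are not cubulated.  Our method also says nothing about irreducible locally symmetric spaces of higher rank.

\section{Main results}\label{S:main}

In this section we assume Theorem \ref{intro:realize}, whose proof occupies \S\ref{S:realize}, and derive the other results.  From now on homology and cohomology have rational coefficients.  We write $p_!$ for the transfer on cohomology, which is the transpose of $p^!$.

\subsection{Flat Hermitian bundles}
The Chern signature is additive under direct sums, multiplicative under tensor products, and natural under pullbacks.  If $p:X'\to X$ is a finite covering and $V$ is a flat Hermitian bundle on $X'$, then taking direct sums over the fibers of $p$ gives a flat Hermitian bundle $p_*V$ on $X$, and
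\begin{equation}\label{eq:push}
  \gamma(p_*V)=p_!\gamma(V).
\end{equation}
Indeed, pull both sides back to a finite cover of $X$ over which $p$ is trivial.  There they become the same sum over the sheets, and pulling back to a finite cover is injective on rational cohomology.

\begin{proof}[Proof of Theorem \ref{intro:flat}]
  Let $\Sigma$ be a closed surface of genus $2$.  A hyperbolic structure gives a
  representation $\pi_1\Sigma\to\SU(1,1)$, and hence a flat Hermitian bundle $W$
  for which $W^+$ and $W^-$ are mutually dual line bundles of degree $\pm1$.  So
  $\gamma(W)$ is a nonzero class of degree $2$.  For $j\ge1$, the external
  tensor power $W_j$ on $\Sigma^j$ therefore has as its Chern signature a nonzero
  class $\omega\in H^{2j}(\Sigma^j)$, with no components in other degrees.

  Given $u\in H^{2j}(\Gamma)$, choose $\phi_{2j}:H_{2j}(\Gamma)\to
  H_{2j}(\Sigma^j)$ whose transpose sends $\omega$ to $u$.  Theorem
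  \ref{intro:realize} provides $p$, $f$ and $k>0$ with $p_!f^*\omega=ku$.  By
  \eqref{eq:push}, $\gamma(p_*f^*W_j)=ku$.  Classes of degree $0$ come from
  trivial representations, and direct sums take care of inhomogeneous classes.
\end{proof}

\subsection{Morse complexity of homology and bordism classes}
Let $V$ be a flat Hermitian bundle on a closed oriented $2m$-manifold $M$.  The cup product gives a form on $H^m(M;V)$ which is Hermitian, after multiplication by $i$ if $m$ is odd.  By the twisted signature theorem \cite{Atiyah,Lusztig,Meyer}, its signature is
\begin{equation}\label{eq:index}
  \Sign(M;V)=\pm\sum_j 2^j\langle\gamma_j(V)\cup L(M),[M]\rangle,
\end{equation}
where $\gamma_j$ is the component of degree $2j$, $L(M)$ is the Hirzebruch class, and the sign depends only on $m$.  On the other hand, computing $H^m(M;V)$ from a Morse function gives
\begin{equation}\label{eq:morse}
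  \lvert\Sign(M;V)\rvert\le\rk V\cdot\MC(M).
\end{equation}

Given $g:M\to B\Gamma$, write
\[s(M)=g_*(L(M)\cap[M])\in H_{\ev}(\Gamma)\]
for the higher signature class.  The space $H_{\ev}(\Gamma;\RR)$ is finite-dimensional; fix a Euclidean norm $|\cdot|$ on it for which different degrees are orthogonal.

\begin{thm}\label{thm:lower}
  For every cubulated hyperbolic group $\Gamma$ there is a $c>0$ such that
  \[\MC(M)\ge c\,|s(M)|\]
  for all closed oriented even-dimensional manifolds $M$ over $B\Gamma$.
\end{thm}
\begin{proof}
  By Theorem \ref{intro:flat}, there are Hermitian representations
  $V_1,\dots,V_r$ for which the classes $u_i=\sum_j2^j\gamma_j(V_i)$ form a basis
  of $H^{\ev}(\Gamma)$.  By \eqref{eq:index} and \eqref{eq:morse},
  \[\MC(M)\ge\max_i\frac{|\langle u_i,s(M)\rangle|}{\rk V_i}.\]
  The right side is a norm on $H_{\ev}(\Gamma;\RR)$, evaluated at $s(M)$.
\end{proof}

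\begin{proof}[Proof of Theorem \ref{intro:norm}]
  If $M^d$ represents $k\alpha$, then the component of $s(M)$ in degree $d$ is
  $k\alpha$.  Hence $\MC(\alpha)\ge c|\alpha|$.  Since $\MC$ is a seminorm,
  expanding in a basis gives $\MC(\alpha)\le C|\alpha|$ for some $C$.  Finally,
  the simplicial norm is a norm on $H_d(\Gamma;\RR)$ by \cite{Mineyev}, so it is
  also equivalent to $|\cdot|$.
\end{proof}

For a bordism class $\beta$, let $\MC(\beta)$ be the least Morse complexity of a representative.  Theorem \ref{thm:lower} shows that the upper bound which \cite{MTW} obtains from surgery theory has the correct order.

\begin{cor}
  Let $X$ be a finite connected complex with cubulated hyperbolic fundamental
  group and let $d\ge6$ be even.  There are constants $c,C>0$ such that
  \[c\,|s(\beta)|\le\MC(\beta)\le C\,|s(\beta)|+C
  \qquad\text{for all }\beta\in\Omega_d(X).\]
\end{cor}
\begin{proof}
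  Only the upper bound remains.  The group $s(\Omega_d(X))$ is finitely generated
  and consists of rational classes, so it is discrete.  Lift a basis of it to
  $\Omega_d(X)$.  Each $\beta$ is then a sum of $O(|s(\beta)|)$ of these lifts and
  their negatives, together with an element of $\ker s$.  On $\ker s$, Morse
  complexity is bounded by \cite[Theorem 2.5]{MTW}.
\end{proof}

We can also handle products, where Morse complexity and simplicial norm no longer have the same kernel.

\begin{cor}
  Let $\Gamma_1,\dots,\Gamma_r$ be cubulated hyperbolic groups.  A class
  $\alpha\in H_d(\Gamma_1\times\dots\times\Gamma_r)$ has $\MC(\alpha)=0$ if and
  only if its K\"unneth component in
  $H_{\ev}(\Gamma_1)\otimes\dots\otimes H_{\ev}(\Gamma_r)$ is zero.
\end{cor}
\begin{proof}
  Since $\MC(M\times N)\le\MC(M)\MC(N)$, a cross product with a factor of odd
  degree has zero Morse complexity by \cite[Theorem A]{MTW}.  Conversely, if the
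  stated component is nonzero, then $\alpha$ pairs nontrivially with a cross
  product of homogeneous even classes.  A multiple of this product is the Chern
  signature of an external tensor product of representations.  Now apply
  \eqref{eq:index} and \eqref{eq:morse}.
\end{proof}

\subsection{Cutting and pasting}
Two closed oriented manifolds over $B\Gamma$ are related by \strong{cutting and pasting} if both are obtained by gluing the same two compact oriented manifolds $W_1$ and $W_2$ along their boundaries, and the two maps to $B\Gamma$ are homotopic on each $W_i$.

\begin{proof}[Proof of Corollary \ref{cor:books}]
  By Theorem \ref{intro:flat} and \eqref{eq:index}, the numbers $\Sign(M;V)$
  determine $s(M)$.  They satisfy Novikov additivity \cite{Meyer,Neumann}:
  \[\Sign(W_1\cup W_2;V)=\Sign(W_1;V)+\Sign(W_2;V).\]
  This proves the first statement.  An open book or mapping torus with page $P$
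  is a union of two copies of $P\times[0,1]$.  Each copy deformation retracts
  into its boundary, so its twisted intersection form is zero.
\end{proof}

\subsection{Other targets}
Taking $Y$ to be a torus in Theorem \ref{intro:realize}, we see that every class in $H^n(\Gamma)$, $n\ge1$, has a positive multiple which is the transfer of a cup product of $n$ classes of degree one.  Taking $Y$ to be an arbitrary manifold gives the following statement, in which $M$ need not be aspherical and $\Gamma$ may have much larger dimension than $M$.

\begin{cor}
  Let $M$ be a closed connected oriented $n$-manifold which represents a nonzero
  rational homology class of some cubulated hyperbolic group.  Then every closed
  connected oriented $n$-manifold $N$ receives a map of nonzero degree from a
  connected finite cover of $M$.
\end{cor}
\begin{proof}
  Choose $\phi_n$ sending the class of $M$ to $[N]$, and pull the resulting
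  covering back to $M$.  The degrees of the maps from its components to $N$ add
  up to $k\ne0$.
\end{proof}

When $M$ is a hyperbolic manifold, this contains the theorem of Sun \cite{Sun}.  It also shows that hyperbolic manifolds dominate all closed oriented manifolds, as conjectured by Kotschick and L\"oh \cite{KL} and proved in dimension $4$ by Gaifullin \cite{Gaifullin}.

\begin{rmk}
  Both hypotheses on $\Gamma$ are needed in Theorem \ref{intro:realize}.  No cover
  of $T^2$ maps to a surface of genus $2$ with nonzero degree.  A cocompact lattice
  in $\Sp(n,1)$, $n\ge2$, is hyperbolic but has property (T), so every map from a
  finite cover of its classifying space to a torus is nullhomotopic.
\end{rmk}

\begin{qn}
  Is Morse complexity a norm on the even-dimensional homology of a closed
  quaternionic hyperbolic manifold?
\end{qn}

\section{Realization of linear maps by finite covers}\label{S:realize}

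We now prove Theorem \ref{intro:realize}.  A \strong{correspondence} from $X$ to $Y$ is a pair $(p,f)$ consisting of a finite covering $p:X'\to X$, possibly disconnected, and a map $f:X'\to Y$.  It acts on homology by $f_*p^!$ and on cohomology by the transpose $p_!f^*$.  Disjoint union of correspondences adds these maps.

In \S\ref{S:partial} we solve the problem with a local homeomorphism in place of the covering.  In \S\ref{S:sparse} we construct the map along which this solution will be pulled back, and in \S\ref{S:embed} we show that the pullback can be completed to a covering.

\subsection{Generalities on cube complexes}
Until \S\ref{S:proof}, $X$ is a compact connected nonpositively curved cube complex whose fundamental group $\Gamma$ is hyperbolic, and $\tilde X$ is its universal cover.

The cubical barycentric subdivision of a cube complex cuts each $n$-cube into $2^n$ closed \strong{orthants}.  Hyperplanes are subcomplexes of this subdivision.  \emph{Paths, geodesics and distances always refer to the $1$-skeleton of the barycentric subdivision}, with edges of length $1$.  In $\tilde X$ this graph is median: any three vertices have a median, which lies on a geodesic between each two of them.  Hyperplanes and half-spaces are convex, and finitely many convex subcomplexes which intersect pairwise have a common vertex.

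We use the following results.
\begin{enumerate}[(F1)]
\item \label{F:special} Some finite cover of $X$ is special \cite{Agol}.  In
  particular, in that cover and in all further covers, hyperplanes are embedded
  and two-sided.
\item \label{F:sep} Quasiconvex subgroups of $\Gamma$ are closed in the profinite
  topology \cite{Agol,HW}.  Consequently, if $\Lambda<\Gamma$ is quasiconvex, each
  compact subset of $\tilde X/\Lambda$ embeds in an intermediate finite cover of
  $X$ \cite{Scott}.
\item \label{F:double} The product of two quasiconvex subgroups of $\Gamma$ is
  also closed \cite{Minasyan}.
\item \label{F:local} There are constants $R_0$ and $\delta$ with the following
  property.  If every subpath of length at most $R_0$ of a nonconstant edge path
  in $\tilde X$ is a geodesic, then the path has distinct endpoints, and every
  geodesic joining them stays within $3\delta$ of it
  \cite[III.H.1.13--1.14]{BH}.
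\end{enumerate}

\subsection{Partial correspondences}\label{S:partial}
Let $Y$ be a finite connected complex with basepoint $*$.  A \strong{partial correspondence} from $X$ to $Y$ consists of a Hausdorff space $U$, a local homeomorphism $\pi:U\to X$, and a map $e:U\to Y$ which equals $*$ outside a compact set $K$, called the support.

Such an object still acts on cohomology.  Represent $y\in H^n(Y)$, $n\ge1$, by a pointed map to a topological abelian group of type $K(\QQ,n)$, and let $U^*y\in H^n(X)$ be the class of the continuous function
\begin{equation}\label{eq:sum}
  x\longmapsto\sum_{u\in\pi^{-1}(x)}y(e(u)).
\end{equation}
If $\pi$ is a finite covering, this is the usual description of $\pi_!e^*y$.

\begin{lem}\label{lem:stable}
  Every graded linear map $\psi:H^{>0}(Y)\to H^{>0}(X)$ has a positive multiple
  of the form $U^*$.
\end{lem}
\begin{proof}
  By Serre's finiteness theorem, a positive multiple of $\psi$ is induced by a
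  stable map from $X$ to $Y$.  Its adjoint is a map
  $g:X\to\Omega^\infty\Sigma^\infty Y$, and the multiple of $\psi$ is
  $y\mapsto g^*\bar y$, where $\bar y$ is the extension of $y$ to an infinite loop
  map.

  By May and Segal \cite{May,Segal}, $\Omega^\infty\Sigma^\infty Y$ is equivalent,
  as an $H$-space containing $Y$, to the space $C(Y)$ of finite configurations of
  points in $\RR^\infty$ with labels in $Y$, in which a point labeled $*$ is
  discarded.  Summing the values of $y$ on the labels defines a class in
  $H^n(C(Y))$.  This class and $\bar y$ are both primitive and both restrict to
  $y$ on $Y$.  Since $H_*(Y)$ generates the rational Pontryagin ring of $C(Y)$,
  they are equal.

  Regard $g$ as a map to $C(Y)$, and let
  \[U=\{(x,z,l)\in X\times\RR^\infty\times(Y\setminus\{*\}) \mid
    z\text{ is a point of }g(x)\text{ with label }l\}.\]
  Let $x_0\in X$, and let $B$ be any closed neighborhood of $*$ which avoids the
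  labels of $g(x_0)$.  For $x$ near $x_0$, the configuration $g(x)$ is obtained by
  continuously moving the points and labels of $g(x_0)$ and adding points with
  labels in $B$.  It follows that the projection $\pi:U\to X$ is a local
  homeomorphism and that $l:U\to Y\setminus\{*\}$ is proper.  Choose a pointed map
  $h:Y\to Y$ which is homotopic to the identity and sends a neighborhood of $*$ to
  $*$.  Then $e=h\circ l$ has compact support, and $U^*y=g^*\bar y$.
\end{proof}

\subsection{Sparse collapses}\label{S:sparse}
A map of cube complexes is a \strong{collapse} if on each cube it forgets some of the coordinates and identifies the resulting face with a cube of the target.  Collapses respect barycentric subdivisions and do not increase distances.  The edges dual to a given hyperplane of the source are either all sent to points or all sent to edges.  In the second case we call the hyperplane \strong{live}.  A collapse is \strong{$R$-sparse} if, in the universal cover of each component of its source, any two live hyperplanes at distance at most $R$ intersect.

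\begin{prop}\label{prop:sparse}
  For every $R$ there are a finite covering $p:X'\to X$ and an $R$-sparse collapse
  $\Psi:X'\to X$ such that $\Psi_*p^!$ is an automorphism of $H_*(X;\QQ)$.
\end{prop}

We may assume that $R\ge2$.  The first step is to pass to a cover in which the way two nearby hyperplanes meet can be read off from their images.

\begin{lem}\label{lem:deep}
  There is a connected finite cover $Z\to X$ whose hyperplanes are embedded and
  two-sided, and such that
  \begin{itemize}
  \item[$(*)$] disjoint hyperplanes of $\tilde X$ at distance at most $R$ have
    disjoint images in $Z$.
  \end{itemize}
\end{lem}
\begin{proof}
  There are finitely many $\Gamma$-orbits of pairs $(H,J)$ of disjoint hyperplanes
  at distance at most $R$.  Take one pair from each orbit.  The stabilizers
  $\Gamma_H$ and $\Gamma_J$ act cocompactly on $H$ and $J$.  So they are
  quasiconvex, and $\{g\in\Gamma\mid gJ\cap H\ne\emptyset\}$ is a finite union of
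  double cosets $\Gamma_Hg\Gamma_J$.  This set does not contain $1$, and it is
  closed by \ref{F:double}.  Choose a normal subgroup of finite index which avoids
  all these sets and lies in the subgroup given by \ref{F:special}.
\end{proof}

Two edges of $\tilde X$ at a common vertex are dual to distinct hyperplanes at distance at most $2$, and they span a square if those hyperplanes cross.  Hence $Z$ has the following properties.
\begin{enumerate}[(a)]
\item \label{Z:a} The edge ends at a vertex are dual to distinct hyperplanes.  In
  particular, the cubes crossed by a hyperplane $H$ form an embedded product
  $H\times[-1,1]$.  We write $H^\pm$ for its two ends.
\item \label{Z:b} Two edges at a vertex span a square whenever their hyperplanes
  cross.
\end{enumerate}

In a cover $p:Z'\to Z$, we \strong{label} each hyperplane, and each edge dual to it, by the image of that hyperplane in $Z$.  Call a correspondence $(p,\Psi)$ from $Z$ to itself \strong{labeled} if $\Psi$ is a collapse which maps each live hyperplane into its label.  Say that it \strong{isolates} a hyperplane $H$ of $Z$ if each live hyperplane labeled $H$ is at distance greater than $R$ from each live hyperplane whose label is disjoint from $H$.

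\begin{lem}\label{lem:graft}
  For every hyperplane $H$ of $Z$ and every integer $n>R$, there is a labeled
  correspondence $(p,\Psi)$ which isolates $H$ and satisfies
  \[\Psi_*p^!\equiv\id\pmod n\]
  on integral cellular chains of $Z$.
\end{lem}
\begin{proof}
  We begin by recalling, in the case that we need, the canonical completion and
  retraction of Haglund and Wise \cite[\S6]{HW}.  For each hyperplane $J$ of $Z$,
  let $s_J$ be the involution of the vertex set which exchanges the endpoints of
  every edge dual to $J$ and fixes all other vertices.  It is well defined by
  \ref{Z:a}.  If $J$ and $J'$ cross, then by \ref{Z:b} the involution $s_J$
  preserves the vertex set of each end of $J'\times[-1,1]$ and commutes with
  $s_{J'}$.  Let $t_J$ be the permutation of the vertices of $H^-$ which is given
  by $s_J$ if $J$ crosses $H$, and is the identity otherwise.  In particular,
  $t_H=\id$.

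  Let $q:C\to Z$ be the covering whose fiber is the vertex set of $H^-$ and whose
  monodromy along each edge dual to $J$ is $t_J$.  This makes sense because the
  monodromy around each square is trivial.  The vertices of $C$ are pairs $(z,h)$
  with $z\in Z$ and $h\in H^-$.

  The assignment $(z,h)\mapsto h$ extends to a collapse $r^-:C\to H^-$.  Indeed,
  consider a cube of $C$ with a vertex $(z,h)$ and edge labels $J_1,\dots,J_d$.
  The edges at $h$ dual to those $J_i$ for which $t_{J_i}$ moves $h$ span a cube
  of $H^-$, by \ref{Z:b} and the flag condition.  The remaining $t_{J_i}$ fix all
  the vertices of this cube, by commutativity.  Let $r^+$ be the composite of
  $r^-$ with the identification $H^-\cong H^+$.  Both $r^-$ and $r^+$ preserve the
  labels of the edges which they do not collapse, and all such labels are
  hyperplanes crossing $H$.  Finally, $H\times[-1,1]$ lifts to $C$ by
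  $z\mapsto(z,\bar z)$, where $\bar z$ is the projection of $z$ to $H^-$.  On this
  lift, $r^\pm$ is the projection to $H^\pm$.

  Now we splice many copies of $C$ into $Z$.  Let $V_0$ be $Z$ with
  $H\times(-1,1)$ removed, and let $V_1,\dots,V_{2n}$ be copies of $C$ with the
  chosen lift of $H\times(-1,1)$ removed.  For each $i$ modulo $2n+1$, attach a
  tube $T_i=H\times[-1,1]$ running from $H^-\subset V_i$ to $H^+\subset V_{i+1}$.
  The result is a finite covering $p:Z'\to Z$.  Define $\Psi:Z'\to Z$ to be
  \begin{itemize}
  \item equal to $p$ on $V_0$ and on the middle tube $T_n$;
  \item $r^-$ on $V_1,\dots,V_n$, and the projection to $H^-$ on
    $T_0,\dots,T_{n-1}$;
  \item $r^+$ on $V_{n+1},\dots,V_{2n}$, and the projection to $H^+$ on
    $T_{n+1},\dots,T_{2n}$.
  \end{itemize}
  These definitions agree at the ends of the tubes, so $(p,\Psi)$ is a labeled
  correspondence.

  The only live hyperplane labeled $H$ is the core of $T_n$.  Every live
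  hyperplane whose label is disjoint from $H$ lies in $V_0$.  A path from $V_0$ to
  $T_n$ must run through $n$ tubes, so $H$ is isolated.

  To compute the effect on chains, sort the open cells of $Z'$ as follows.  Those
  of $V_0\cup T_n$ contain exactly one lift of each cell of $Z$, and on them
  $\Psi=p$.  For $1\le i\le n$, the cells of $V_i$ together with those crossed by
  the core of $T_{i-1}$ form a copy of the cells of $C$, on which $\Psi=r^-$.  For
  $n<i\le2n$, the cells of $V_i$ together with those crossed by the core of $T_i$
  form another copy, on which $\Psi=r^+$.  Therefore
  \[\Psi_*p^!=\id+n\,(r^-_*+r^+_*)\,q^!.\qedhere\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:sparse}]
  Two labeled correspondences $(p_i,\Psi_i)$, with total spaces $Z_1$ and $Z_2$,
  can be composed.  The total space of the composite is
  \[\{(z_1,z_2)\in Z_1\times Z_2\mid\Psi_1(z_1)=p_2(z_2)\},\]
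  its covering map is $p_1(z_1)$, and its collapse is $\Psi_2(z_2)$.  It is again
  labeled, and the chain map it induces is the composite of the two given ones.
  The projections to $Z_1$ and $Z_2$ do not increase distances, and each takes a
  live hyperplane into a live hyperplane with the same label.  So the composite
  isolates every hyperplane which is isolated by either factor.

  Let $d$ be the degree of $Z\to X$, and choose a prime $n>\max(R,d)$.  Composing
  the correspondences of Lemma \ref{lem:graft} over all hyperplanes of $Z$, we get
  a labeled correspondence which isolates every hyperplane and induces the
  identity on chains modulo $n$.  Its collapse is $R$-sparse.  For if two live
  hyperplanes in the universal cover were disjoint and at distance at most $R$,
  then their labels would be disjoint by $(*)$, contradicting isolation.

  Compose both the covering and the collapse with $Z\to X$.  This does not change
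  which hyperplanes are live.  The resulting chain map of $X$ is congruent to
  $d\cdot\id$ modulo $n$, so it has nonzero determinant in each degree.  It is
  therefore an isomorphism on rational chains, and hence on rational homology.
\end{proof}

\subsection{Completing the pullback to a covering}\label{S:embed}
Let $(U,\pi,e)$ be a partial correspondence from $X$ to $Y$ with support $K$.  Say that the cube structure of $X$ is \strong{fine} for $U$ if its cubes are embedded and each $u\in K$ has a neighborhood which $\pi$ maps homeomorphically onto a set containing every cube that meets a cube containing $\pi(u)$.  Since $K$ is compact, every sufficiently fine cubical subdivision of $X$ has this property.

\begin{lem}\label{lem:embed}
  Suppose that the cube structure of $X$ is fine for $U$.  Let $X'$ be a finite
  cover of $X$ and $\Psi:X'\to X$ an $R_0$-sparse collapse, where $R_0$ is as in
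  \ref{F:local}.  Then there is a correspondence $(q,f)$ from $X'$ to $Y$ such
  that $q_!f^*=\Psi^*U^*$ in positive degrees.
\end{lem}
\begin{proof}
  We may treat the components of $X'$ separately, so assume that
  $X'=\tilde X/\Gamma'$.  We also write $\Psi$ for the composite
  $\tilde X\to X'\to X$.

  \smallskip\noindent\emph{Step 1: a cellular neighborhood of the support.}
  For a vertex $v$ of $X$, let $N(v)$ be the union of the orthants containing $v$.
  Let $D\subset U$ be the union of all lifts of the sets $N(v)$ which meet $K$.
  Since $U$ is Hausdorff, two lifts of a connected set are equal or disjoint.  The
  lifts of $N(v)$ are open in $\pi^{-1}(N(v))$, so only finitely many of them meet
  $K$.  By fineness, each $N(v)$ containing $\pi(u)$ lifts through $u$ whenever
  $u\in K$.  Thus $D$ is a finite complex, immersed in the barycentric subdivision
  of $X$, whose interior contains $K$.

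  A cube which meets $N(v)$ has $v$ as a vertex, and meets $N(v)$ in an orthant.
  Using fineness once more, we obtain the following property.
  \begin{itemize}
  \item[$(\dagger)$] If $u\in D$ and $\sigma$ is a cube containing $\pi(u)$, then
    $\sigma$ has a lift through $u$, and this lift meets $D$ in a union of
    orthants.
  \end{itemize}

  Consider the fiber products
  \[D'=\{(x,u)\in X'\times D\mid\Psi(x)=\pi(u)\},\qquad
    \hat D=\{(x,u)\in\tilde X\times D\mid\Psi(x)=\pi(u)\}.\]
  They are cube complexes immersed in the barycentric subdivisions of $X'$ and
  $\tilde X$, and $D'=\hat D/\Gamma'$ is finite.

  \smallskip\noindent\emph{Step 2: short paths can be straightened.}
  Let $\eta$ be an edge path in $\hat D$ of length at most $R_0$, and let
  $\bar\eta$ be its image in $\tilde X$, with endpoints $a$ and $b$.  We claim that
  some geodesic from $a$ to $b$ lifts to a path in $\hat D$ with the same endpoints
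  as $\eta$.

  Let $H_1,\dots,H_d$ be the live hyperplanes which meet $\bar\eta$.  By
  sparseness they intersect pairwise.  Remove from $\tilde X$ the open cubes
  crossed by all the other live hyperplanes, and let $B$ be the component of what
  remains that contains $\bar\eta$.  This is a convex subcomplex which meets every
  $H_i$.  Hence there is a barycentric vertex $w\in B\cap H_1\cap\dots\cap H_d$.
  It is the center of a cube of $B$, which $\Psi$ maps onto a $d$-cube $\sigma$ of
  $X$.

  For a barycentric vertex $x$, let $\rho(x)\in\{-1,0,1\}^d$ record whether $x$
  lies on one side of $H_i$, on $H_i$, or on the other side.  Two vertices of $B$
  with the same value of $\rho$ are joined by a geodesic in $B$ along which $\rho$
  is constant, and $\Psi$ collapses every edge of this geodesic.  All values of
  $\rho$ occur in the cube centered at $w$.  So we may identify $\sigma$ with
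  $[-1,1]^d$ in such a way that $\Psi=\rho$ on the barycentric $1$-skeleton of $B$.

  In particular, $\Psi\bar\eta$ lies in $\sigma$.  By $(\dagger)$, the
  $D$-coordinate of $\eta$ lies in a single lift of $\sigma$, and this lift meets
  $D$ in a union $O$ of orthants.  Regarding $O$ as a subset of $[-1,1]^d$, we have
  $\rho(a),\rho(b)\in O$.

  Let $z$ be the median of $a$, $b$ and $w$.  Choose geodesics $[a,z]$ and $[z,b]$.
  They lie in $B$, and together they form a geodesic from $a$ to $b$.  The first
  extends to a geodesic from $a$ to $w$, and $\rho(w)=0$.  So at each of its
  vertices, every coordinate of $\rho$ is either zero or equal to its value at $a$.
  Therefore $\Psi[a,z]$ lies in every orthant containing $\rho(a)$, and in
  particular in $O$.  In the same way $\Psi[z,b]\subset O$.  Lifting these paths to
  our lift of $\sigma$ proves the claim.

  \smallskip\noindent\emph{Step 3: the components are quasiconvex.}
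  Let $\hat E$ be a component of $\hat D$.  By Step 2, the image in $\tilde X$ of a
  geodesic of $\hat E$ satisfies the hypothesis of \ref{F:local}.  It follows that
  the immersion $\hat E\to\tilde X$ is injective on vertices, and hence injective,
  and that its image is quasiconvex.  The stabilizer $\Lambda<\Gamma'$ of $\hat E$
  acts on it cocompactly, so $\Lambda$ is a quasiconvex subgroup.  The component
  $\hat E/\Lambda$ of $D'$ embeds in $\tilde X/\Lambda$.  By \ref{F:sep}, it
  embeds in a finite cover of $X'$, compatibly with the projections to $X'$.

  \smallskip\noindent\emph{Step 4: extending the map.}
  Taking the disjoint union of these covers over the components of $D'$, we get a
  finite covering $q:X''\to X'$ with $D'\subset X''$.  (If $D'$ is empty, take
  $X''=X'$.)  The set of $(x,u)\in D'$ with $u$ in the interior of $D$ maps to $X'$
  by a local homeomorphism, so it is open in $X''$.  It contains the compact set of
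  pairs with $u\in K$.  Hence we obtain a continuous map $f:X''\to Y$ by setting
  $f(x,u)=e(u)$ on $D'$ and $f=*$ elsewhere.  For each $x\in X'$,
  \[\sum_{x''\in q^{-1}(x)}y(f(x''))=\sum_{u\in\pi^{-1}(\Psi(x))}y(e(u)).\]
  By \eqref{eq:sum}, this says that $q_!f^*y=\Psi^*U^*y$.
\end{proof}

\subsection{Proof of Theorem \ref{intro:realize}}\label{S:proof}
By \cite{Agol}, $\Gamma$ has a torsion-free subgroup of finite index.  Its quotient of the CAT(0) cube complex is a compact nonpositively curved cube complex $X$, which we regard as a finite cover $\kappa:X\to B\Gamma$.  Since $\kappa_*\kappa^!=\deg\kappa\cdot\id$, a correspondence from $X$ realizing a multiple of the maps $\phi_n\kappa_*$ gives one from $B\Gamma$ realizing a multiple of the $\phi_n$.  So it suffices to prove the theorem for $X$.  As $H_*(X)$ is finite-dimensional, the $\phi_n$ factor through the homology of a finite connected subcomplex of $Y$, and we may assume that $Y$ is finite.

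Let $\mathcal L$ be the finite-dimensional space of graded linear maps $H^{>0}(Y)\to H^{>0}(X)$, and let $\psi\in\mathcal L$ be the transpose of the $\phi_n$.  If $\psi=0$, a constant map will do.  Otherwise, apply Lemma \ref{lem:stable} to the elements of a basis of $\mathcal L$ and to their negatives.  This gives partial correspondences $U_1,\dots,U_s$ such that every element of $\mathcal L$ is a nonnegative rational combination of $U_1^*,\dots,U_s^*$.

Subdivide $X$ so that its cube structure is fine for all the $U_i$, and let $R_0$ be the constant of \ref{F:local} for the subdivided complex.  Proposition \ref{prop:sparse} gives a finite covering $p:X'\to X$ and an $R_0$-sparse collapse $\Psi:X'\to X$ such that
\[A=p_!\Psi^*:H^*(X)\to H^*(X)\]
is invertible.  By Lemma \ref{lem:embed}, there are correspondences $(q_i,f_i)$ from $X'$ to $Y$ inducing $\Psi^*U_i^*$.  Then $(pq_i,f_i)$ is a correspondence from $X$ to $Y$ inducing $AU_i^*$.

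Finally, choose integers $k>0$ and $k_i\ge0$ with $kA^{-1}\psi=\sum_ik_iU_i^*$.  The disjoint union of $k_i$ copies of $(pq_i,f_i)$, over all $i$, induces $\sum_ik_iAU_i^*=k\psi$ on cohomology, and hence $k\phi_n$ on $H_n$ for every $n\ge1$.\qed

\end{document}
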